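\documentclass[aps,onecolumn,amsmath,amssymb,nofootinbib]{revtex4-1}

\newcommand{\PP}{\mathbb{P}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newenvironment{pf}{\par\noindent\textit{Proof.} }{\hfill$\square$\par\medskip}

\begin{document}

\title{The Lyapunov time and the chaotic area\\ of the standard map for large nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every sufficiently large nonlinearity parameter $K$ the standard map has one dominant chaotic sea, an ergodic (in fact Bernoulli) component of area $A=1-O(K^{-2})$. The accelerator mode islands show that the order $K^{-2}$ is optimal. In this sea the Lyapunov characteristic number is $LCN=\ln(K/2)+O(K^{-2}\ln^3K)$, and the metric entropy obeys the same formula. This establishes Chirikov's value $\ln(K/2)$. The best earlier result has an error $O(1)$ in the entropy and an exceptional area $O(1/\ln K)$. We also bound, uniformly in time, the area of the sticky orbits with a low finite time Lyapunov number, and we find the mean Poincar\'e recurrence time of every box whose side exceeds a constant times $1/K$.
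\begin{description}
\item[PACS numbers] 05.45.-a
\end{description}
\end{abstract}

\maketitle

\section{Introduction}

In a typical area preserving mapping, islands of stability coexist with chaotic orbits. The characteristic times of such a system depend on how much area the chaotic orbits occupy, on whether they form a single sea, and on how fast they separate. The basic model for these questions is the standard map $f$,
\begin{equation}\label{map}
x'=x+y',\qquad y'=y+\frac{K}{2\pi}\sin(2\pi x)\qquad(\mathrm{mod}\ 1).
\end{equation}

Harsoula, Karamanos and Contopoulos \cite{HKC} studied the characteristic times of this map numerically. For large $K$ they found a single chaotic sea with area $A$ close to 1, a Lyapunov characteristic number fitted by $LCN=0.925\ln K$, and a mean recurrence time $A\epsilon^{-2}$ for a box of side $\epsilon$. Chirikov \cite{Chi} had predicted $LCN\approx\ln(K/2)$ by treating the successive phases as independent.

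Proofs are difficult because islands exist for a residual set of large $K$ \cite{Dua}. For a long time the results concerned the Hausdorff dimension of the chaotic set \cite{Gor}, or modified systems such as the map with noise \cite{BXY}. In September 2026 OpenAI \cite{OAI} proved that the metric entropy $h$ is positive for all large $K$, so that some ergodic component has positive area. Slijep\v{c}evi\'c \cite{Sli} then proved that $h=\ln K+O(1)$, and that for fixed $\theta<1$ the orbits with exponent below $\theta\ln K$ have area $O(1/\ln K)$. These are the strongest results known to us. They do not identify the constant $-\ln2$, and they allow the chaotic set to consist of many small components. We prove the following.

\begin{theorem}
There are constants $K_0$ and $C$ such that for every $K\ge K_0$:

(a) There is an invariant set $\Sigma$, on which $f$ is ergodic and Bernoulli with respect to area, whose area satisfies
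\begin{equation}\label{mainA}
1-A\le CK^{-2}.
\end{equation}

(b) Almost all orbits in $\Sigma$ have the same Lyapunov characteristic number, and
\begin{equation}\label{mainL}
|LCN-\ln(K/2)|\le CK^{-2}\ln^3K,\qquad |h-\ln(K/2)|\le CK^{-2}\ln^3K .
\end{equation}

(c) The initial conditions for which $n^{-1}\ln\|Df^n\|<0.99\ln K$ for at least one $n\ge C\ln K$ have area at most $CK^{-2}\ln^2K$.

Moreover $1-A\ge K^{-2}/C$ along a sequence $K\to\infty$.
\end{theorem}

From \cite{OAI,Sli} we use one result, the cancellation estimate (\ref{canc}) below. We also owe two ideas to those papers. A stretch of fast growth makes its two ends nearly independent \cite{OAI}, and this leads to a quadratic inequality at fixed $K$ \cite{Sli}. Both papers control the \emph{mean} relative loss of growth, which is of order $1/\ln K$ already after one iteration. We control instead the \emph{probability} of a late loss of growth, which is far smaller. The main new steps are a product estimate that covers all time scales at once (Lemma \ref{Lprod}) and a deterministic growth criterion (Lemma \ref{Ldet}).

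The plan is the following. Section II deals with the deviation vectors and section III with the visits of an orbit to the strips of weak stretching. In section IV we prove the product estimate, and in section V we deduce part (c). Section VI gives the chaotic area and section VII the Lyapunov time. Section VIII contains the consequences for recurrence and diffusion, and section IX the conclusions.

\section{The deviation vectors}

In the coordinates $z=(x_0,x_1)=(x-y,x)$ an orbit is a sequence with
\begin{equation}\label{rec}
x_{i+1}+x_{i-1}=\phi(x_i)\quad(\mathrm{mod}\ 1),\qquad \phi(x)=2x+\frac K{2\pi}\sin(2\pi x),
\end{equation}
and $f$ is the shift. We write $\PP$ for area. It is invariant under the shift and under the time reversal $x_i\to x_{1-i}$. Two successive positions are independent and uniformly distributed. Throughout, $K$ is large and $M=K+4$. The constants $C$ do not depend on $K$, the orbit or the times, and $o(1)$ tends to zero as $K\to\infty$, uniformly in everything else.

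By a \emph{solution} we mean a solution of the variational equation
\begin{equation}\label{var}
u_{i+1}+u_{i-1}=v_iu_i,\qquad v_i=v(x_i),\quad v(x)=2+K\cos(2\pi x).
\end{equation}
We call the time $i$ a \emph{site} and the pair $(i,i+1)$ the \emph{link} $i$. The size of $u$ on this link is $[u]_i=\max(|u_i|,|u_{i+1}|)$. It changes by a factor at most $M$ between neighbouring links. The Wronskian $u_iw_{i+1}-u_{i+1}w_i$ of two solutions does not depend on $i$, and its modulus is at most $2[u]_i[w]_i$.

Let $d(a,\cdot)$ be the solution with $d(a,a)=0$ and $d(a,a+1)=1$, and put $d_i=d(0,i)$. If $u,w$ have Wronskian 1, then $d(a,b)=u_aw_b-w_au_b$. The matrix $T_{a,b}$ carries $(u_a,u_{a+1})$ to $(u_b,u_{b+1})$. Its entries are $\pm d(a',b')$ with $a'\in\{a,a+1\}$ and $b'\in\{b,b+1\}$. It has determinant 1, so $\|T_{a,b}\|=\|T_{b,a}\|$ in the Euclidean operator norm. The derivative $Df^n$ is conjugate to $T_{0,n}$ by a fixed matrix.

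The \emph{cancellation estimate} is proved in \cite{OAI}, and again with explicit constants in \cite{Sli}. It states that there are constants $\delta_0,\gamma,C>0$ such that, for all large $K$ and all $r\ge1$,
\begin{equation}\label{canc}
\PP\Big(\min(\|T_{0,-r}\|,\|T_{0,r}\|)\ge M^{(1-\delta_0)r},\ \ \|T_{-r,r}\|\le M^{\delta_0r}\Big)\le Ce^{-\gamma r}.
\end{equation}
We fix $c=\min(\delta_0/20,10^{-3})$.

The forward \emph{failure time} is
\begin{equation}
n_+=\min\{n\ge1:\ [d]_n<M^{(1-c)n}\},
\end{equation}
with $n_+=\infty$ if there is no such $n$. The backward failure time $n_-$ is the same quantity for the reversed orbit. We write $n_\pm(p)$ for the failure times of $f^pz$, which are counted from the link $p$.

\begin{lemma}\label{Ldec}
If $n_+>n\ge1$, there is a solution $s$ with $s_0=1$ and $[s]_i\le M^{-(1-4c)i}$ for $0\le i\le n$. If $n_+=\infty$, one solution satisfies this for all $i\ge0$.
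\end{lemma}

\begin{pf}
For $1\le i\le n$ choose $i^*\in\{i,i+1\}$ with $|d_{i^*}|=[d]_i$. Let $s^{(i)}$ be the solution equal to 1 at 0 and to 0 at $i^*$. Its Wronskian with $d$ is 1, so $[s^{(i)}]_i=1/[d]_i$. We have $s^{(i+1)}-s^{(i)}=\kappa_id$, and evaluation at $i^*$ gives
\[
|\kappa_i|\le \frac{M}{[d]_i[d]_{i+1}}\le M^{c-2(1-c)i}.
\]
Since $[d]_i\le M^i$, the solution $s=s^{(n)}$ satisfies $[s]_i\le M^{-(1-c)i}+2M^{c-(1-2c)i}\le M^{-(1-4c)i}$ for $1\le i\le n$. In particular $[s]_0=1$. If $n_+=\infty$ we let $n\to\infty$.
\end{pf}

A site $i$ is \emph{critical} if $|v_i|<M^{1-c/20}$. A link $i$ is \emph{weak} if $|v_iv_{i+1}|<4$. We have
\begin{equation}\label{small}
\PP(|v_0|\le w)\le Cw/K\quad(w>0),\qquad \PP(|v_0v_1|\le w)\le CwK^{-2}\ln K\quad(w\ge1).
\end{equation}
The first bound is elementary. The second follows from it by independence, if we treat separately $|v_1|<1/K$ and the $O(\ln K)$ dyadic ranges of $|v_1|$ above $1/K$. The next lemma is a form of Worpitzky's classical criterion for continued fractions.

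\begin{lemma}\label{Lwor}
Let $a\le b$, and suppose that none of the links $a,\dots,b-1$ is weak.

(i) If $|u_{a-1}|\le|v_au_a|/2$, then $|u_{i-1}|\le|v_iu_i|/2\le|u_{i+1}|$ for $a\le i\le b$. The time reversed statement also holds.

(ii) Every solution satisfies $|u_i|\le M\max(|u_a|,|u_b|)$ for $a\le i\le b$.
\end{lemma}

\begin{pf}
In (i) the first inequality at $i$ gives the second by eq. (\ref{var}). The second at $i<b$ gives the first at $i+1$, because $2/|v_i|\le|v_{i+1}|/2$. For (ii) let $a<b$, so that $4/M\le|v_i|\le M$ on $[a,b]$. By eq. (\ref{var}) the numbers $w_i=|v_i|^{1/2}|u_i|$ satisfy $2w_i\le w_{i-1}+w_{i+1}$ for $a<i<b$. Their maximum is therefore attained at $a$ or $b$.
\end{pf}

In particular, if none of the links $1,\dots,n-1$ is weak, then
\begin{equation}\label{prodv}
|d_{n+1}|\ge\prod_{i=1}^n\frac{|v_i|}2 .
\end{equation}

We say that there is a \emph{peak} of radius $r\ge2$ at the link $j$ if some nonzero solution has $[u]_{j\pm r}\le M^{-(1-10c)r}[u]_j$ for both signs. A link $p$ is \emph{near a peak} if there are such $j$ and $r$ with $|p-j|\le3r$.

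\begin{lemma}\label{Lpeak}
A given link is near a peak with probability at most $CK^{-2}\ln^2K$.
\end{lemma}

\begin{pf}
Consider a peak at $0$ with $[u]_0=1$. Then $\|T_{0,\pm r}\|\ge M^{(1-10c)r}/\sqrt2$. Choose a solution $w$ with $[w]_0=1$ whose Wronskian with $u$ is 1. Since $[w]_{\pm r}\le M^r$, the entries of $T_{-r,r}$ are at most $2M^{10cr}$ in modulus. Thus the event in (\ref{canc}) occurs. The radii $r>r_1=(3/\gamma)\ln K$ therefore contribute at most $\sum_{r>r_1}C(6r+1)e^{-\gamma r}\le CK^{-2}$.

By Lemma \ref{Lwor}(ii), a peak of radius $r$ at $j$ requires a weak link in $[j-r,j+r]$. So the radii $r\le r_1$ require a weak link within distance $4r_1$ of the given link. By (\ref{small}) this has probability at most $CK^{-2}\ln^2K$.
\end{pf}

\section{The visits to the critical strips}

Given $V\ge4$, call a site \emph{deep} if $|v_i|<V$. If $i<j$ are consecutive deep sites, the sites $i,\dots,j-1$ form a \emph{gap}. Given $\delta\in(0,1)$, an interval of $m$ sites is \emph{crowded} if more than $\delta m$ of them are critical. We count orbits by the integer coding familiar from the anti-integrable limit \cite{AA}.

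\begin{lemma}\label{Lcount}
For each $\delta$ there is $V_0(\delta)\ge4^{1/\delta}$ such that, for $V_0(\delta)\le V\le K^{c/20}$ and all $m\ge1$,
\begin{align}
\PP(\text{the sites }0,\dots,m-1\text{ form a crowded gap})&\le CV^3K^{-2}2^{-m},\label{gap}\\
\PP([1,m]\text{ is crowded and has no deep site})&\le V^{-\delta m/2}.\label{free}
\end{align}
\end{lemma}

\begin{pf}
Restrict $\PP$ to the event that none of the sites $1,\dots,m$ is deep and at least $k$ of them are critical. We claim that $(x_0,x_{m+1})$ then has a density at most $C_1^mV^{-k}$, where $C_1\ge1$ is an absolute constant. Since $\partial x_{m+1}/\partial x_1=d_{m+1}$, this density is the sum of $1/|d_{m+1}|$ over the orbit segments in the event with the given endpoints.

Take all $x_i$ in $[0,1)$. For $W=V,2V,4V,\dots$ the set $W\le|v|<2W$ consists of at most four intervals, of length at most $CW/K$, on each of which $v$ has a fixed sign. Code a segment by the intervals containing the $x_i$ and by the integers $k_i=\phi(x_i)-x_{i-1}-x_{i+1}$, for $1\le i\le m$. Two segments with the same code and endpoints coincide. Indeed, by the mean value theorem their difference satisfies $4|\xi_i|\le|\xi_{i-1}|+|\xi_{i+1}|$, and it vanishes at both ends.

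For an interval of level $W$, the integer $k_i$ has at most $C(1+W^2/K)$ values. By (\ref{prodv}) the site contributes a factor at most $2/W$ to the bound for $1/|d_{m+1}|$. The total weight of a site is thus at most $C\sum_W(1/W+W/K)$. This is at most $C$ in general, and at most $C(1/V+K^{-c/20})\le 2C/V$ for a critical site. Summing over the at most $2^m$ choices of the critical sites proves the claim. It is trivial for $m=0$.

Now take $V_0^{\delta/2}\ge2C_1$. Integration over all endpoints gives (\ref{free}). A crowded gap has at least $\delta m-1$ critical sites among $1,\dots,m-1$, while $x_0$ and $x_m$ lie in a set of length at most $CV/K$. This gives (\ref{gap}).
\end{pf}

Unless stated otherwise we now take
\begin{equation}\label{par}
\delta=c^5,\qquad V_0(\delta)\le V\le K^{c/20},\qquad L=\Big\lceil\frac{6\ln K}{\delta^2\ln V}\Big\rceil,\qquad \eta=V^3K^{-2}\ln^2K .
\end{equation}
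Thus $120/(c\delta^2)\le L\le C\ln K$ and $\eta=o(1)$. All estimates are uniform in $V$. At the end we use its two extreme values.

A link $p$ is \emph{tame} if $[p-2L,p+2L]$ contains no weak link and at most $7\delta L$ critical sites. It is \emph{exposed} if, for some $1\le n\le L$, one of the intervals $[p+1,p+n]$ and $[p-n+1,p]$ contains more than $cn/3$ critical sites.

\begin{lemma}\label{Ltame}
(i) A given link fails to be tame with probability at most $C\eta$.

(ii) An interval of $L$ links that contains a tame link contains at most $42c^4L$ exposed links.

(iii) If $p$ is not exposed and there is no weak link within distance $L$ of it, then the sites $p,p+1$ are not critical and $n_\pm(p)>L$.
\end{lemma}

\begin{pf}
(i) Let $J=[p-2L,p+2L]$. We exclude a weak link in $J$, a crowded gap starting in $J$, and a crowded subinterval of $J$ that has length at least $\delta L$ and no deep site. By (\ref{small}), (\ref{gap}) and (\ref{free}) the excluded probability is at most
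\[
CL\,(K^{-2}\ln K+V^3K^{-2}+K^{-3})\le C\eta .
\]
The interval $J$ consists of complete gaps, at most one further deep site, and at most two intervals without deep sites. So it now has at most $\delta(4L+1)+1+2\delta L\le7\delta L$ critical sites.

(ii) For a finite set $S$ of integers, at most $|S|/\theta$ integers $q$ have $|S\cap[q+1,q+n]|>\theta n$ for some $n$. To see this, cover these $q$ from left to right by disjoint intervals $[q,q+n)$. We apply this in both directions of time, with $\theta=c/3$, to the critical sites within distance $2L$ of the tame link.

(iii) The first statement is the case $n=1$ of the definition. In (\ref{prodv}) with $n\le L$, a noncritical factor is at least $M^{1-c/10}$ and a critical one is at least $1/M$. Hence $|d_{n+1}|\ge M^{(1-c/10-2c/3)n}\ge M^{(1-c)n}$. The same holds backwards.
\end{pf}

\section{The forward and backward failure times}

The quantity that we want to bound is
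\begin{equation}\label{bN}
b_N=\PP\big(\|T_{0,n}\|<M^{(1-c/2)n}\ \text{for some } n\in[L,N]\big).
\end{equation}
We show that the late forward failures are covered by nearly horizontal strips of total width $O(b_N)$ in the square $(x_0,x_1)$. The late backward failures are then covered by nearly vertical strips, and the two families overlap in an area $O(b_N^2)$.

We first describe nearby orbits by the Lyapunov--Perron method. In this section eq. (\ref{rec}) is iterated in the real numbers, without the modulo. Let $1\le m\le\infty$, and suppose that along the orbit of $z$ there is a solution with
\begin{equation}\label{s99}
s_0=1,\qquad |s_j|\le M^{-0.99j}\quad(1\le j\le m).
\end{equation}
For sequences $w=(w_j)_{1\le j\le m}$ put
\[
|w|_\omega=\sup_jM^{-\omega j}|w_j|,\qquad (Gw)_j=-\sum_{i=1}^m d_{\min(i,j)}\,s_{\max(i,j)}\,w_i .
\]
Then $(Gw)_0=0$ and $(Gw)_{j+1}+(Gw)_{j-1}-v_j(Gw)_j=w_j$ for $1\le j<m$. Suppose that $|e_i|\le CM^{1-0.9i}$ and $-0.99\le\omega\le1$. From $|d_i|\le M^{i-1}$ we get, both for $i<j$ and for $i\ge j$,
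\[
M^{\omega(i-j)}\,|d_{\min(i,j)}\,s_{\max(i,j)}\,e_i|\le CM^{-0.89i}.
\]
Summing over $i$, with $ew$ the termwise product, we obtain
\begin{equation}\label{contr}
|G(ew)|_\omega\le o(1)\,|w|_\omega .
\end{equation}

Let $R(\xi)_i=\phi(x_i+\xi_i)-\phi(x_i)-v_i\xi_i$. On the ball $|\xi|_{-0.9}\le4$ the derivative of $R$ is multiplication by $e_i=v(x_i+\xi_i)-v_i$, which obeys the bound above. Hence $GR$ has Lipschitz constant $o(1)$ on this ball, and $GR(0)=0$. Also $|s|_{-0.9}=o(1)$. For finite $m$ put $\rho=1/|d|_{-0.9}$. By the contraction principle, the equation
\begin{equation}\label{LP}
\xi=\alpha s+\beta d+GR(\xi),\qquad |\alpha|\le2,\quad|\beta|\le3\rho,
\end{equation}
has a unique solution $\xi(\alpha,\beta)$ in the ball, and it is $C^1$ in the parameters. For $m=\infty$ the same holds with the term $\beta d$ omitted. With $\xi_0=\alpha$, the sequence $x_j+\xi_j$, $0\le j\le m$, is an orbit segment.

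The derivatives $\tilde s=\partial_\alpha\xi$ and $\tilde d=\partial_\beta\xi$ solve the variational equation of this new orbit. They satisfy $\tilde s=s+G(e\tilde s)$ and $\tilde d=d+G(e\tilde d)$. Using (\ref{contr}) with $\omega=-0.99$ and $\omega=1$ we find
\begin{equation}\label{der}
|\tilde s_j|\le2M^{-0.99j},\qquad |\tilde d_j|\le2M^{j-1},\qquad \tilde d_1=1+o(1).
\end{equation}
Then $|e_i\tilde d_i|\le CM^{0.1i}$, and substitution in the definition of $G$ gives
\begin{equation}\label{der2}
|\tilde d_j-d_j|\le CM^{0.11j}.
\end{equation}

\begin{lemma}\label{Lprod}
For every $N$ we have $\PP(L\le n_+\le N)\le b_N$ and
\begin{equation}\label{prod}
\PP(L\le n_+\le N,\ L\le n_-\le N)\le Cb_N^2 .
\end{equation}
\end{lemma}

\begin{pf}
Let $z\in[0,1]^2$ have $n_+=n\in[L,N]$, and put $m=n+1$. Lemma \ref{Ldec} gives a solution that decays up to the link $n-1$. It has $[s]_n\le M^{1-(1-4c)(n-1)}\le M^{-0.99(n+1)}$, because $n\ge500$. So (\ref{s99}) holds. Define
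\[
B(z,\lambda)=\{z'\in[0,1]\times\mathbb R:\ |x'_j-x_j|\le\lambda M^{-0.9j}\ \text{for }1\le j\le n+1\}.
\]
If $z'\in B(z,2)$ and $\xi_j=x'_j-x_j$, then $\xi-GR(\xi)$ solves (\ref{var}) at the sites $1,\dots,n$. It therefore equals $\alpha s+\beta d$, with $|\alpha|\le1$ and $|\beta|\le(2+o(1))\rho$. Hence $\xi=\xi(\alpha,\beta)$. We draw three conclusions.

(1) By (\ref{der}), $B(z,2)$ lies in the strip $|x_1'-X(x_0')|\le4\rho$. Here $X(x_0+\alpha)=x_1+\xi_1(\alpha,0)$ has slope $o(1)$.

(2) If $|\beta|\le\rho/2$, then $|\xi(\alpha,\beta)|_{-0.9}\le1$. Since $\tilde d_1=1+o(1)$, the set $B(z,1)$ has area at least $\rho/2$.

(3) Along the orbit of any $z'\in B(z,1)$, the solutions $\tilde s$ and $\tilde d$ have initial data $(1,o(1))$ and $(0,1+o(1))$. By (\ref{der}), (\ref{der2}) and the failure of $z$ at time $n$, we have $[\tilde s]_n\le1$ and $[\tilde d]_n\le2M^{(1-c)n}$. Thus $\|T_{0,n}(z')\|\le CM^{(1-c)n}<M^{(1-c/2)n}$, and $z'$ belongs (mod 1) to the event in (\ref{bN}). Taking $z'=z$ proves the first assertion.

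We now make a Vitali selection. For $n=L,\dots,N$ in turn, choose a maximal family of sets $B(z,1)$ with $n_+(z)=n$ that are disjoint from each other and from those already chosen. They lie in $[0,1]\times[-1,2]$, and they are finite in number because $\rho\ge M^{-2(N+1)}$. Call their centres $z_k$ and their widths $\rho_k$. By (2) and (3), $\sum_k\rho_k\le6b_N$.

For any $z$ with $L\le n_+(z)\le N$, the set $B(z,1)$ meets some $B(z_k,1)$ with $n_+(z_k)\le n_+(z)$. The triangle inequality gives $z\in B(z_k,2)$. So the strips (1) of the $z_k$ cover $\{L\le n_+\le N\}$, and their mirror images in the diagonal cover $\{L\le n_-\le N\}$. As all slopes are $o(1)$, the strip $k$ meets the mirror image of the strip $l$ in an area at most $C\rho_k\rho_l$. Summing over $k$ and $l$ gives (\ref{prod}).
\end{pf}

\section{Stickiness and the finite time Lyapunov number}

A sticky orbit has a low finite time Lyapunov number for a long time \cite{HKC}. We now show that a low value forces the orbit to contain many exceptional links. The argument concerns a single orbit and uses no probability.

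\begin{lemma}\label{Ldet}
Let $n\ge15/c$, and let $Z\subset[1,n-1]$ be a set of at most $c^2n/60$ links. Suppose that for every other link $p\in[1,n-1]$: (a) the sites $p$ and $p+1$ are not critical, (b) $\max(n_+(p),n_-(p))\ge n$, and (c) $p$ is not near a peak. Then $\|T_{0,n}\|\ge M^{(1-c/2)n}$.
\end{lemma}

\begin{pf}
\emph{Choice of a solution.} Let $(u_n,u_{n+1})=(1,\theta)$ with $|\theta|\le1$. Then $u_p=d(p,n+1)-\theta\,d(p,n)$. Put $D_p=[d(p,\cdot)]_n$. For $\sigma\le1/2$, the set of $\theta$ with $|u_p|<\sigma D_p$ is empty if $|d(p,n)|<D_p/2$, and otherwise it has length at most $4\sigma$. Since $\sum_{k\ge1}4M^{-ck}<2$, we can fix $\theta$ so that
\begin{equation}\label{gen}
|u_p|\ge M^{-c(n-p)}D_p\qquad(0\le p\le n).
\end{equation}
Let $g(i)=\log_M[u]_i$. Then $g(n)=0$ and $|g(i+1)-g(i)|\le1$. The solutions $d(p,\cdot)$ and $d(p+1,\cdot)$ have Wronskian 1, so $2D_pD_{p+1}\ge1$ and
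\begin{equation}\label{glow}
g(p)\ge-c(n-p)-o(1)\qquad(0\le p<n).
\end{equation}

Call the links of $[1,n-1]\setminus Z$ \emph{clean}. Call a link $i$ \emph{descending} if $|u_{i+1}|\le|u_i|$, and \emph{ascending} otherwise. By (a) and eq. (\ref{var}), a clean descending link has $g(i-1)-g(i)\ge1-c/10$, and a clean ascending link has $g(i+1)-g(i)\ge1-c/10$.

\emph{Ascending links are few.} Let $p$ be clean and ascending. Let $j$ be the first clean descending link after $p$, or $j=n$ if there is none, and put $\ell=j-p$. We claim that
\begin{equation}\label{claim}
|Z\cap[p,j)|\ge c\ell/5 .
\end{equation}
Suppose not. All clean links in $[p,j)$ are ascending, so
\begin{equation}\label{rise}
g(j)-g(i)\ge(j-i)-c\ell/2\qquad(p\le i\le j).
\end{equation}
With $g(j)\le n-j$ and (\ref{glow}) this gives $(1+c)(n-j)\ge(1-3c/2)\ell-o(1)$. Hence $n-j\ge\ell/2$, and in particular $j$ is clean and descending. If $i$ is the first descending link after $p$, then $|u|$ has a local maximum at the site $i$, so $|v_i|\le2$. Thus $i-1\in Z\cap[p,j)$, and therefore $\ell>5/c$. By (b) there are two cases.

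If $n_-(j)\ge n$, the time reversed Lemma \ref{Ldec} gives a solution with $s_{j+1}=1$, $s_j=o(1)$ and $[s]_p\le M^{-(1-4c)\ell}$. Since $j$ is descending, the Wronskian of $u$ and $s$ has modulus at least $[u]_j/2$. It is also at most $2[u]_p[s]_p$. Hence $g(p)>g(j)$, contrary to (\ref{rise}).

If $n_+(j)\ge n$, Lemma \ref{Ldec} gives a solution with $s_j=1$ and $[s]_i\le M^{-(1-4c)(i-j)}$ for $j\le i\le n$. Write $u=u_js+\beta\,d(j,\cdot)$. The Wronskians of $s$ with $u$ and with $d(j,\cdot)$, evaluated at the link $n$, give $|\beta|\le2[s]_n$ and $1\le2D_j[s]_n$. By (\ref{gen}),
\[
|\beta|\le4|u_j|\,M^{c(n-j)}[s]_n^2\le4|u_j|\,M^{-(2-9c)(n-j)} .
\]
Take $r=\lfloor\ell/2\rfloor$, so that $2\le r\le n-j$ and $\ell\le3r$. Since $[d(j,\cdot)]_{j+r}\le M^r$, we get $[u]_{j+r}\le5M^{-(1-9c)r}[u]_j$. By (\ref{rise}), $[u]_{j-r}\le M^{-(1-2c)r}[u]_j$. So there is a peak of radius $r$ at $j$, and $p$ is near it, contrary to (c). This proves (\ref{claim}).

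\emph{Conclusion.} Going from left to right, we cover all clean ascending links by disjoint intervals $[p,j)$ of this kind. By (\ref{claim}) their number is at most $5|Z|/c$. So all but at most $1+6|Z|/c$ of the links $1,\dots,n$ are clean and descending, and
\[
g(0)-g(n)\ge(1-c/10)n-2-12|Z|/c\ge(1-0.3c)n-2 .
\]
The lemma follows from $\|T_{0,n}\|\ge M^{g(0)-g(n)}/\sqrt2$ and $0.2cn\ge3$.
\end{pf}

We can now bound $b_N$ by induction. Fix $N\ge L-1$. Call a link $p$ \emph{rare} if it is not tame, or it is near a peak, or both $n_+(p)$ and $n_-(p)$ lie in $[L,N]$. This definition commutes with the shift. By Lemmas \ref{Lpeak}, \ref{Ltame}(i) and \ref{Lprod}, a given link is rare with probability at most $C(\eta+b_N^2)$.

Suppose that $\|T_{0,n}\|<M^{(1-c/2)n}$ for some $n\in[L,N+1]$. Let $Z$ consist of the links in $[1,n-1]$ that are rare or exposed. Any other link has noncritical sites and $n_\pm(p)>L$, by Lemma \ref{Ltame}(iii). As it is not rare, one of its failure times exceeds $N$. Thus it satisfies (a), (b) and (c), and Lemma \ref{Ldet} shows that $|Z|>c^2n/60$.

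Cover $[1,n-1]$ by at most $2n/L$ intervals of $L$ links. By Lemma \ref{Ltame}(ii), at most $84c^4n\le c^2n/120$ of its links are both tame and exposed. So more than $c^2n/120$ of the links $1,\dots,n$ are rare. By the maximal ergodic inequality, the probability that this happens for some $n$ is at most $120/c^2$ times the probability that a given link is rare. Therefore
\begin{equation}\label{boot}
b_{N+1}\le C_2(\eta+b_N^2),\qquad b_{L-1}=0,
\end{equation}
with $C_2$ independent of $N$, $V$ and $K$. For large $K$ we have $4C_2^2\eta\le1$, and induction gives $b_N\le2C_2\eta$ for all $N$. Hence
\begin{equation}\label{binf}
b_\infty=\lim_{N\to\infty}b_N\le CV^3K^{-2}\ln^2K .
\end{equation}
Lemma \ref{Lprod} extends to this limit, with $n_\pm\le N$ replaced by $n_\pm<\infty$. The choice $V=V_0(\delta)$ in (\ref{binf}) proves part (c) of the theorem.

\section{The chaotic area}

In this section we take $V=K^{c/20}$ in (\ref{par}). Then $L$ is a constant and $b_\infty\le1/K$. By (\ref{prodv}), a failure time smaller than $L$ requires a critical site in $[-L,L]$, which has probability $o(1)$. With Lemma \ref{Lprod}, each of the sets $\{n_+=\infty\}$ and $\{n_-=\infty\}$ has area $1-o(1)$.

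We first show that these sets lie in one ergodic component. We use the following criterion of Rodriguez Hertz, Rodriguez Hertz, Tahzibi and Ures \cite{RRTU}. Let $O$ be a hyperbolic fixed point of a $C^2$ volume preserving diffeomorphism of a closed manifold. Let $\Lambda^s$ be the set of Lyapunov regular points whose Pesin stable manifold meets $W^u(O)$ transversally, and define $\Lambda^u$ symmetrically. If both sets have positive volume, then they coincide up to a null set, and on this set the map is ergodic with nonzero exponents.

If $n_+(z)=\infty$, we solve (\ref{LP}) with $m=\infty$. The points $(x_0+\alpha,x_1+\xi_1(\alpha))$, $|\alpha|\le2$, form a $C^1$ graph of slope $o(1)$. Their orbits approach that of $z$ at a uniform exponential rate, so for regular $z$ this graph lies in the stable manifold of $z$. In the same way, $n_-(z)=\infty$ gives a nearly vertical unstable curve of height 4.

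The fixed point $O=(0,0)$ has $v_i=K+2$. It is hyperbolic and has $n_\pm=\infty$. Its unstable curve crosses transversally the stable curve of every $z\in[0,1]^2$ with $n_+=\infty$, and symmetrically for $n_-=\infty$. The criterion gives an ergodic component $\Sigma$, with nonzero exponents, such that up to null sets
\begin{equation}\label{sea}
\Sigma\supset\{n_+=\infty\}\cup\{n_-=\infty\}.
\end{equation}
By Pesin's theorem \cite{Pes}, $\Sigma$ consists of $k$ cyclically permuted pieces, on each of which $f^k$ is Bernoulli. The criterion applies also to $f^k$, with the same sets $\Lambda^{s}$ and $\Lambda^{u}$. So $f^k$ is ergodic on $\Sigma$, and $k=1$.

Let $Y$ be the complement of $\Sigma$. At almost every point of $Y$ both failure times are finite. Either both are at least $L$, or there is a critical site in $[-L,L]$. By (\ref{prod}) and the invariance of $Y$,
\begin{equation}\label{Y1}
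\PP(Y)\le CK^{-2}+(2L+1)\,\PP(Y\cap\{\text{site 0 is critical}\}).
\end{equation}

To bound the last term we apply Lemma \ref{Lcount} afresh, with the constants $\delta'=1/(4L+2)$ and $V'=V_0(\delta')$ in place of $\delta$ and $V$. By Poincar\'e recurrence, almost every orbit has either no deep site, or deep sites arbitrarily far in both directions. In the first case the frequency of its critical sites is almost surely at most $\delta'$, by (\ref{free}) and the Borel--Cantelli lemma. In the second case the orbit is a union of gaps, so this frequency is at most $\delta'$ plus the frequency of the sites in crowded gaps. By (\ref{gap}), a given site lies in a crowded gap with probability at most $CK^{-2}\sum_m m2^{-m}$. Integrating the frequencies over the invariant set $Y$ and using Birkhoff's theorem, we get
\[
\PP(Y\cap\{\text{site 0 is critical}\})\le\delta'\,\PP(Y)+CK^{-2}.
\]
Then (\ref{Y1}) becomes $\PP(Y)\le\PP(Y)/2+CK^{-2}$. This proves part (a).

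The optimality of (\ref{mainA}) follows from the known scaling of the accelerator mode islands \cite{KRW,MSV}, which we recall. Fix $a\in(0,4)$, and for a large integer $l$ define $K>0$ by $K(K-2\pi l)=2a$. With $x_i=1/4+q_i/(\pi K)$ and bounded $q_i$, eq. (\ref{rec}) becomes
\[
q_{i+1}-2q_i+q_{i-1}=a-q_i^2+O(K^{-2}).
\]
This is a small analytic area preserving perturbation of the H\'enon map. For all but finitely many $a$, the elliptic fixed point $q=\sqrt a$ of that map has no low order resonance and a nonzero twist. For such an $a$, Moser's twist theorem gives an invariant disc whose area in the variables $q$ is bounded above and below independently of $l$. On the torus its area is of order $K^{-2}$. It lies outside $\Sigma$ up to a null set, because $\Sigma$ is ergodic and larger than the disc. Thus $1-A\ge K^{-2}/C$ for these $K$.

\section{The Lyapunov time}

We compute the $LCN$ as a mean stretching number, as in \cite{HKC}, but along the stable direction. For almost every $z\in\Sigma$ there is a nonzero solution $u$, unique up to a factor, that decays as $i\to+\infty$. Its exponent is $-LCN$. Put
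\[
\nu_i=\max(|u_i|,M^{-2}|u_{i+1}|),\qquad \psi(z)=\ln(\nu_0/\nu_1).
\]
Since $M^{-2}[u]_i\le\nu_i\le[u]_i$, we have $|\psi|\le3\ln M$. The sums of $\psi$ along an orbit telescope, so Birkhoff's theorem gives
\begin{equation}\label{birk}
A\cdot LCN=\int_\Sigma\psi\,d\PP .
\end{equation}

Now take $V=V_0(\delta)$ in (\ref{par}), so that $\eta$ and $b_\infty$ are $O(K^{-2}\ln^2K)$. Let $\Gamma$ be the set of $z\in\Sigma$ for which the link 0 is tame and some link $p\in[2,L-1]$ is not exposed and has $n_+(p)=\infty$.

If the link 0 is tame, Lemma \ref{Ltame} shows that at least $L/2$ of the links in $[2,L-1]$ are not exposed and have $n_+(p)>L$. By Lemma \ref{Lprod}, the expected number of links in this interval with $L\le n_+(p)<\infty$ is at most $Lb_\infty$. Markov's inequality then gives
\begin{equation}\label{Gam}
1-\PP(\Gamma)\le(1-A)+C\eta+2b_\infty\le CK^{-2}\ln^2K .
\end{equation}

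On $\Gamma$, the solution $u$ is proportional to the decaying solution that Lemma \ref{Ldec} provides at the link $p$. Hence $0\ne|u_p|\ge|u_{p+1}|$. The site $p$ is not critical, so the reversed Lemma \ref{Lwor}(i) applies from $p$ down to 0. It gives
\[
|u_2/u_1|\le2/|v_2|\le M,\qquad |u_1/u_0|\le2/|v_1|\le M .
\]
Therefore $\nu_0=|u_0|$ and $\nu_1=|u_1|$. Since $|v_1v_2|\ge4$ on $\Gamma$,
\begin{equation}\label{psi}
\psi=\ln\Big|v_1-\frac{u_2}{u_1}\Big|=\ln|v_1|+O\Big(\frac1{|v_1v_2|}\Big).
\end{equation}
By (\ref{small}), summed over the dyadic ranges of $|v_1v_2|$ between 4 and $M^2$, the last term has integral $O(K^{-2}\ln^2K)$ over $\Gamma$.

Outside $\Gamma$, both $|\psi|$ and $|\ln|v_1||$ are at most $3\ln M$, unless $|v_1|<1/M$. By (\ref{small}), the integral of $|\ln|v_1||$ over the set $|v_1|<1/M$ is $O(K^{-2}\ln K)$. Combining this with (\ref{birk}), (\ref{Gam}) and (\ref{psi}), we obtain
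\begin{equation}
A\cdot LCN=\int_0^1\ln|2+K\cos(2\pi x)|\,dx+O(K^{-2}\ln^3K).
\end{equation}
The integral equals $\ln(K/2)$ by Jensen's formula, because both roots of $(K/2)(\zeta^2+1)+2\zeta$ lie on the unit circle. With (\ref{mainA}) this proves the estimate for the $LCN$.

By Pesin's formula \cite{Pes}, $h$ is the integral of the nonnegative exponent over the torus. Thus $0\le h-A\cdot LCN\le(1-A)\ln M$, which gives the estimate for $h$. The proof of the theorem is complete. For the Lyapunov time $t_L=1/LCN$ it gives
\begin{equation}
t_L=\frac1{\ln(K/2)}+O\Big(\frac{\ln K}{K^2}\Big).
\end{equation}

The power $K^{-2}$ cannot be improved in both estimates (\ref{mainL}) at once. Inside the island of section VI the $v_i$ are bounded, and so is the exponent. On the rest of $Y$ the exponent is at most $\ln M=LCN+O(1)$. Hence $LCN-h\ge K^{-2}\ln K/C$ for those values of $K$.

\section{The Poincar\'e recurrence time and the diffusion}

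By Kac's formula \cite{Kac,Mei}, the integral of the first return time over a box equals the area of the union of all images of the box. A box of side $\epsilon$ with $\epsilon^2>1-A$ meets $\Sigma$ in positive area, so by ergodicity its images cover almost all of $\Sigma$. The mean recurrence time over the box therefore lies between $A\epsilon^{-2}$ and $\epsilon^{-2}$. By (\ref{mainA}),
\begin{equation}\label{kac}
\langle t_r\rangle=\epsilon^{-2}\big(1-O(K^{-2})\big)\qquad\text{for every box with }\epsilon\ge C/K,
\end{equation}
wherever the box is placed. A restriction on $\epsilon$ of this order is needed, since a smaller box can lie inside an accelerator mode island.

For the diffusion, $y$ is followed without the modulo. The symmetry $(x,y)\to(-x,-y)$ commutes with $f$ and preserves area. It preserves $\Sigma$, because $A>1/2$. So $\sin(2\pi x)$ has mean zero on $\Sigma$, and $(y_n-y_0)/n\to0$ for almost every orbit of the sea, however long it is dragged by the islands. Averaging over the whole torus, we get by dominated convergence
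\begin{equation}\label{ball}
\lim_{n\to\infty}\frac{\langle(y_n-y_0)^2\rangle}{n^2}\le\Big(\frac K{2\pi}\Big)^2(1-A)\le C .
\end{equation}

\section{Conclusions}

For every sufficiently large $K$, with no exceptional parameter values, we have obtained the following.

A) One ergodic and Bernoulli chaotic sea fills the phase space except for an area $O(K^{-2})$. This bound covers the islands of all periods together, as well as any other chaotic components. The accelerator mode islands attain its order.

B) The $LCN$ of the sea and the metric entropy equal $\ln(K/2)$ up to $O(K^{-2}\ln^3K)$. The fit $0.925\ln K$ of \cite{HKC} agrees with $\ln(K/2)$ near $K=10^4$, but it is not the asymptotic law.

C) The orbits whose finite time Lyapunov number ever falls below $0.99\ln K$ after the first $C\ln K$ iterations occupy an area $O(K^{-2}\ln^2K)$.

D) The mean Poincar\'e recurrence time is $\epsilon^{-2}$, with a relative error $O(K^{-2})$, for every box of side $\epsilon\ge C/K$.

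E) Almost no orbit of the sea is ballistic. We have not proved that the diffusion in the sea is normal, as reported in \cite{HKC}. The threshold $K_0$ given by our argument is also very large, so the theorem does not cover the values of $K$ used in numerical work.

\begin{thebibliography}{99}
\bibitem{HKC} M. Harsoula, K. Karamanos and G. Contopoulos, \emph{Characteristic times in the standard map}, arXiv:1810.11294 (2018).
\bibitem{Chi} B. V. Chirikov, Phys. Rep. \textbf{52}, 263 (1979).
\bibitem{Dua} P. Duarte, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{11}, 359 (1994).
\bibitem{Gor} A. Gorodetski, Commun. Math. Phys. \textbf{309}, 155 (2012).
\bibitem{BXY} A. Blumenthal, J. Xue and L.-S. Young, Ann. of Math. \textbf{185}, 285 (2017).
\bibitem{OAI} OpenAI, \emph{Positive metric entropy for the standard map at large parameters}, preprint (23 September 2026), github.com/openai/math. Eq. (\ref{canc}) is the theorem ``Cancellation estimate'' of its section 3.
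\bibitem{Sli} S. Slijep\v{c}evi\'c, \emph{Positivity of metric entropy of the standard map at large parameters}, arXiv:2611.09361 (2026). Eq. (\ref{canc}) is the ``scarcity of cancellations'' proved in its first appendix.
\bibitem{AA} S. Aubry and G. Abramovici, Physica D \textbf{43}, 199 (1990).
\bibitem{RRTU} F. Rodriguez Hertz, M. A. Rodriguez Hertz, A. Tahzibi and R. Ures, \emph{New criteria for ergodicity and nonuniform hyperbolicity}, Duke Math. J. \textbf{160}, 599 (2011).
\bibitem{Pes} Ya. B. Pesin, Russian Math. Surveys \textbf{32}(4), 55 (1977).
\bibitem{KRW} C. F. F. Karney, A. B. Rechester and R. B. White, Physica D \textbf{4}, 425 (1982).
\bibitem{MSV} N. Miguel, C. Sim\'o and A. Vieiro, Regul. Chaotic Dyn. \textbf{18}, 469 (2013).
\bibitem{Kac} M. Kac, Bull. Amer. Math. Soc. \textbf{53}, 1002 (1947).
\bibitem{Mei} J. D. Meiss, Chaos \textbf{7}, 139 (1997).
\end{thebibliography}

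\end{document}
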